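\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Open Problem}
\numberwithin{equation}{section}
\newcommand{\hh}{\mathbb{H}^3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Thin Spectra on Hyperbolic 3-Manifolds]{Thin Spectra on Hyperbolic 3-Manifolds: Symmetry and Long Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which parts of the unitary dual of $\mathrm{PSL}_2(\C)$ must be occupied by the spectrum of a closed hyperbolic 3-manifold of large volume, and show that almost nothing is forced. Fix any closed hyperbolic 3-manifold. We prove that every finite set of representations, of any spins and energies, lies in a uniform spectral gap of an expanding tower of finite covers, provided it avoids a fixed countable set. We also construct an infinite tower whose spectra, for all spins at once, lie in a closed set of Hausdorff dimension zero. It follows that there are complete hyperbolic 3-manifolds of bounded geometry and infinite volume whose Laplace spectrum has dimension zero. The results hold for Laplace-type operators on any closed Riemannian manifold with large fundamental group. The proof has two main ingredients: the high multiplicities forced by a quasirandom deck group, and the use of the length of a cycle as a substitute for the spectral parameter.
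\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Spectra of hyperbolic 3-manifolds}
Let $G=\mathrm{PSL}_2(\C)$ and let $M=\Gamma\backslash\hh$ be a closed oriented hyperbolic 3-manifold. The nontrivial irreducible unitary representations of $G$ are labelled by the points of
$$
U=\{(t,0): t\in[0,\infty)\cup i(0,1)\}\cup\{(t,J): t\in\R,\ J\in\Z_{>0}\},
$$
and $J$ is called the spin. Write $\sigma(M)\subset U$ for the set of those that occur in $L^2(\Gamma\backslash G)$. Let $\Delta_J=\nabla^*\nabla$ be the Laplacian on $(T^*M)^{\otimes J}$. Then \cite[Section 2]{BMP}
\begin{equation}\label{eq:dictionary}
(t,J)\in\sigma(M)\quad\Longrightarrow\quad t^2+J+1\in\spec(\Delta_J).
\end{equation}
We write $\lambda_1(M)$ for the first positive eigenvalue on functions.

Bonifacio, Maz\'a\v{c} and Pal \cite{BMP} used the conformal bootstrap and the trace formula to exhibit windows of $U$ that $\sigma(M)$ has to meet. As the volume grows, the spectrum contains more and more points, and one might expect such windows to shrink. This does happen along towers of regular covers that exhaust $\hh$, where the spectrum becomes dense in the tempered dual \cite{DW}. For a simple Lie group of higher rank it happens along \emph{every} infinite tower of covers of a compact quotient \cite{ABB}. How much of this rigidity survives in rank one is a theme of Sarnak's lectures \cite{Sarnak}.

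\subsection{Gaps at large volume}
A \emph{tower} over $M$ will mean a sequence of connected finite covers $\cdots\to M_2\to M_1\to M$ whose degrees tend to infinity. Our first result is that, up to a countable set, no representation is forced.

\begin{theorem}\label{thm:gaps}
For every closed oriented hyperbolic 3-manifold $M$ there is a countable set $\mathcal C\subset U$ with the following property. For every finite set $\Pi\subset U\setminus\mathcal C$ there are a neighborhood $\mathcal N$ of $\Pi$ and a tower $(M_n)$ over $M$ such that
$$
\sigma(M_n)\cap\mathcal N=\emptyset\quad\text{for all }n,\qquad \inf_n\lambda_1(M_n)>0.
$$
\end{theorem}

The second result is that one tower can avoid nearly all of $U$ at once.

\begin{theorem}\label{thm:thin}
Every closed oriented hyperbolic 3-manifold has a tower $(M_n)$ such that the closure of $\bigcup_n\sigma(M_n)$ in $U$ has Hausdorff dimension zero.
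\end{theorem}

A group is \emph{large} if it has a finite-index subgroup that surjects onto a nonabelian free group. Fundamental groups of closed hyperbolic 3-manifolds are large by Agol's theorem \cite[Theorem 9.2]{Agol}, and we use nothing else about them. Both theorems are special cases of the following one.

\begin{theorem}\label{thm:general}
Let $X$ be a closed connected Riemannian manifold with large fundamental group. Let $\Delta_0,\Delta_1,\dots$ be non-negative self-adjoint operators of Laplace type on Hermitian vector bundles over $X$.
\begin{enumerate}
\item There is a countable set $\mathcal C\subset[0,\infty)\times\Z_{\geq0}$ such that for every finite set $\Pi\subset[0,\infty)\times\Z_{\geq0}$ disjoint from $\mathcal C$ there are $\delta>0$ and a tower $(X_n)$ over $X$, with $\inf_n\lambda_1(X_n)>0$, satisfying
$$
\dist\big(\lambda,\spec(\Delta_J|X_n)\big)\geq\delta\qquad\text{for all }(\lambda,J)\in\Pi\text{ and all }n.
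$$
\item There are closed sets $\mathcal S_J\subset[0,\infty)$ of Hausdorff dimension zero, a tower $(X_n)$, and a connected cover $X_\infty$ of infinite degree, such that
$$
\spec(\Delta_J|X_n)\subset\mathcal S_J\qquad\text{for all }J\text{ and all }n\leq\infty.
$$
\end{enumerate}
\end{theorem}

In particular, every closed hyperbolic 3-manifold has an infinite-volume cover whose $L^2$ spectrum has dimension zero, and so has gaps at arbitrarily high energy. Theorem~\ref{thm:general} also applies to closed hyperbolic surfaces, to closed arithmetic hyperbolic manifolds of simplest type in every dimension \cite{Lubotzky}, and to Hodge Laplacians and squares of Dirac operators on them.

Earlier constructions of uniform gaps in the tempered spectrum concern the bottom of a single series. Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAGLZ} found hyperbolic 3-manifolds of unbounded volume with a gap at $(t,J)=(0,1)$; see also \cite{Zung,LL}. Adve and Giri \cite{AG} obtained a gap at zero for the Dirac operator on hyperbolic surfaces. We know of no earlier infinite family of closed hyperbolic 3-manifolds with a uniform gap at a real $t\neq0$.

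The closest analogue of our results is the work of Koll\'ar and Sarnak \cite{KS}, who showed that every point of $[-3,3)$ lies in a gap of some infinite family of cubic graphs. Particular Schreier graphs with Cantor spectrum appear in \cite{BG}. On a covering manifold one can create any finite number of gaps by choosing the metric \cite{Post,ST}. In our setting the metric is given and only the cover may be chosen.

\subsection{Summary of the method}
Covers pulled back from a free group $F$ are described by Schreier graphs, and a suitable function of the Laplacian becomes a hopping operator on such a graph. A finite graph has discrete spectrum. We want to join infinitely many copies of it by links so weak that the eigenvalues hardly spread.

The first step produces weak links for operators with finitely many internal degrees of freedom. We take a Cayley graph of $\mathrm{SL}_2(\mathbb F_p)$. All its nontrivial representations have large dimension, a fact exploited for a different purpose by Sarnak and Xue \cite{SX}. By Schur orthogonality, the off-diagonal spectral measure between two typical edges has small total variation. Boole's identity then shows that the two edges barely interact at most energies.

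This step gives no control over which energies are good. The second step fixes an energy $E$ and uses graphs with two very long cycles. Only finitely many Bloch waves travel along the cycles, so the problem reduces to a finite unitary scattering matrix together with the phases accumulated by the waves. For all but countably many $E$, changing the length of the cycles rotates these phases just as a spectral parameter would. We apply the first step to that parameter, and then choose the length.

The third step concatenates long insulating stretches whose gaps cover almost all energies, which makes the remaining bands exponentially narrow. This idea comes from the theory of limit-periodic Schr\"odinger operators \cite{Avila,DFL}.

\subsection{Outline}
Section~\ref{sec:setup} translates the problem to the free group. The three steps occupy Sections~\ref{sec:symmetry}, \ref{sec:energy} and~\ref{sec:thin}. The theorems are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:final} discusses what remains open.

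\section{Covers and operators over a free group}\label{sec:setup}

\subsection{Operators}
Let $F$ be the free group on $x,y$. All representations are unitary.

\begin{definition}
An \emph{operator over $F$} is a finite formal sum $A=\sum_g a_g\,g$, where the $a_g$ are compact operators on a separable Hilbert space $H$ and $a_{g^{-1}}=a_g^*$. For a representation $\rho$ of $F$ on $\V$, put
$$
\rho(A)=\sum_g a_g\otimes\rho(g),\qquad \sigma(A)=\bigcup_\rho\spec\rho(A).
$$
We fix $R\geq1$ such that $a_g=0$ whenever $g$ has word length greater than $R$.
\end{definition}

The set $\sigma(A)\subset\R$ is bounded. It is closed, because we can take direct sums of representations.

Fix a nonprincipal ultrafilter $\omega$. Given representations $\rho_n$ on $\V_n$, let $\rho_\omega$ be their ultraproduct, acting on $\V_\omega$.

\begin{lemma}\label{lem:limit}
Let $b_1,\dots,b_k$ be compact operators on $H$, and suppose that $u_n\in H\otimes\V_n$ has the form $\sum_i(b_i\otimes1)w_{i,n}+o(1)$ with $w_{i,n}$ bounded. Then the ultralimit of $(u_n)$ lies in $H\otimes\V_\omega$. Moreover, every nonzero $E\in\sigma(A)$ is an eigenvalue of some $\rho(A)$.
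\end{lemma}

\begin{proof}
The first claim is clear when the $b_i$ have finite rank, and it follows in general by norm approximation. Approximate eigenvectors satisfy $u_n=E^{-1}\rho(A)u_n+o(1)$, so their ultralimit is an eigenvector.
\end{proof}

\subsection{Labelled graphs}
A right $F$-set $Y$ is the same thing as a Schreier graph, with edges $v\to vx$ and $v\to vy$. We write $A_Y$ for the operator given by the permutation representation:
$$
(A_Yu)(v)=\sum_ga_gu(vg),\qquad u\in\ell^2(Y;H).
$$
Label the edges of $Y$ by elements of a group. The \emph{holonomy} $\mathrm{hol}(v,g)$ is the product of the labels along the path from $v$ to $vg$ spelled by $g$, with a label inverted when its edge is crossed backwards.

\begin{definition}
A \emph{labelled graph} $P$ is a finite connected Schreier graph $Y$, with a base vertex and with edges labelled by elements of $F$, such that the holonomy $\pi_1(Y)\to F$ is onto. For a representation $\rho$ on $\V$, the representation $P\rho$ on $\ell^2(Y;\V)$ is
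$$
\big((P\rho)(g)u\big)(v)=\rho(\mathrm{hol}(v,g))\,u(vg).
$$
\end{definition}

There are countably many labelled graphs. We have $(P\rho)(A)=\rho(A^P)$ for an operator $A^P$ over $F$ whose coefficients act on $\ell^2(Y;H)$. In particular,
\begin{equation}\label{eq:monotone}
\sigma(A^P)\subset\sigma(A).
\end{equation}
For an $F$-set $\Omega$, let $P\Omega$ be the set $Y\times\Omega$ with the action $(v,z)g=(vg,z\,\mathrm{hol}(v,g))$. It is transitive if $\Omega$ is, and
\begin{equation}\label{eq:pullback}
\spec A_{P\Omega}\subset\sigma(A^P).
\end{equation}
If $\Omega$ underlies a second labelled graph $P'$, then $P\Omega$ inherits labels from it. This gives a labelled graph $PP'$ with $(PP')\rho=P(P'\rho)$ and $A^{PP'}=(A^P)^{P'}$.

\subsection{Three links}
The next lemma is our basic way of producing labelled graphs. An \emph{$x$-cycle} is an orbit of $x$.

\begin{lemma}\label{lem:links}
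Let $Y$ be a finite connected Schreier graph with three marked $x$-edges. Suppose that they lie on different $x$-cycles, and that no path of length at most $R$ contains two of them. Let $A_Y+V_i$ be the operator obtained from $A_Y$ by inserting the sign $-1$ on the $i$-th marked edge. Then there is a labelled graph $P$ such that every nonzero $E\in\sigma(A^P)$ is an eigenvalue of
\begin{equation}\label{eq:linked}
A_Y\otimes1+\sum_{i=1}^3V_i\otimes e_i
\end{equation}
for some orthogonal projections $e_1,e_2,e_3$ on a Hilbert space.
\end{lemma}

\begin{proof}
Let $\Lambda=\langle s_1,s_2,s_3\mid s_i^2=1\rangle$. Label the $i$-th marked edge by $s_i$ and all other edges by $1$. Deleting the marked edges leaves $Y$ connected, so the holonomy maps onto $\Lambda$.

The words of even length in $\Lambda$ form a free group of rank two, which we identify with $F$. The corresponding double cover of $Y$ is a labelled graph $P$. The representation $P\rho$ is equivalent to the one obtained from $Y$, with its labels in $\Lambda$, and $\tau=\mathrm{Ind}_F^\Lambda\rho$.

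Put $e_i=(1-\tau(s_i))/2$. A path of length at most $R$ crosses at most one marked edge, say the $i$-th, and if it does so $k$ times then its holonomy acts by $1+((-1)^k-1)e_i$. Hence $(P\rho)(A)$ is equivalent to \eqref{eq:linked}. Now apply Lemma~\ref{lem:limit} to $A^P$.
\end{proof}

\subsection{From manifolds to operators}\label{ssec:manifolds}
Let $X$ and $\Delta_J$ be as in Theorem~\ref{thm:general}. After passing to a finite cover, we may fix an epimorphism $\pi_1X\to F$. Every $F$-set $\Omega$ then determines a cover $X_\Omega$.

Choose a nonzero, real, even Schwartz function $h$ with compactly supported Fourier transform, and put $f(\lambda)=h(\sqrt\lambda)$. This is a nonconstant entire function of $\lambda$. By finite propagation speed for the wave equation, $f(\Delta_J)$ has a smooth kernel supported within a distance of the diagonal that does not depend on $J$ \cite{CGT}. Its kernel on $X_\Omega$ is obtained from its kernel on the regular $F$-cover by summing over lifts.

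Choose a bounded fundamental domain in the regular $F$-cover, and let $H_J$ be the space of $L^2$ sections over it. We obtain an operator $A^{(J)}$ over $F$, with Hilbert--Schmidt coefficients on $H_J$ of norm at most $\sup|h|$, such that $f(\Delta_J|X_\Omega)=A^{(J)}_\Omega$ for every $\Omega$. The direct sum
$$
A=\bigoplus_{J\geq0}\frac{A^{(J)}}{J+1}
$$
again has compact coefficients. By \eqref{eq:pullback}, for every labelled graph $P$ and every $\Omega$,
\begin{equation}\label{eq:transfer}
\lambda\in\spec(\Delta_J|X_{P\Omega})\quad\Longrightarrow\quad\frac{f(\lambda)}{J+1}\in\sigma(A^P).
\end{equation}
So our task is to make $\sigma(A^P)$ small.

\section{Weak links from symmetry}\label{sec:symmetry}

We write $|\cdot|$ for Lebesgue measure. Boole's identity (see \cite{Loomis}) states that, for finitely many real $\lambda_k$ and positive $w_k$, the set of real $E$ with $|\sum_kw_k/(\lambda_k-E)|>T$ has measure $2\sum_kw_k/T$. Splitting complex weights into four parts gives
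\begin{equation}\label{eq:boole}
\Big|\Big\{E\in\R:\Big|\sum_k\frac{w_k}{\lambda_k-E}\Big|>T\Big\}\Big|\leq\frac{16}{T}\sum_k|w_k|,\qquad w_k\in\C.
\end{equation}

\begin{proposition}\label{prop:measure}
Let $A$ be an operator over $F$ with $\dim H<\infty$. For every $\varepsilon>0$ there is a labelled graph $P$ with $|\sigma(A^P)|<\varepsilon$.
\end{proposition}

\begin{proof}
Let $p$ be a large prime and $Q=\mathrm{SL}_2(\mathbb F_p)$. Send $x$ and $y$ to the two elementary unipotent generators, and let $Y=Q$ be the resulting Cayley graph. Left translations $U_q$ commute with $A_Y$. By a theorem of Frobenius, every nontrivial irreducible representation of $Q$ has dimension at least $(p-1)/2$. Implied constants below depend only on $A$.

Let $V$ be the change in $A_Y$ caused by the sign $-1$ on the edge $1\to x$. It involves only the vertices within distance $R$ of this edge. So $V=\iota v\iota^*$, where $\iota\colon\C^r\to\ell^2(Y;H)$ sends the standard basis to orthonormal vectors each supported at one vertex, and $r,\|v\|=O(1)$. For real $E$ outside the finite spectra of $A_Y$ and $A_Y+V$, define the $r\times r$ matrices
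$$
g_q(E)=\iota^*(A_Y-E)^{-1}U_q\,\iota,\qquad g'(E)=\iota^*(A_Y+V-E)^{-1}\iota.
$$

\emph{The diagonal term.} Each entry of $g'$ has the form appearing in \eqref{eq:boole}, with $\sum|w_k|\leq1$. Therefore
\begin{equation}\label{eq:diag}
\|g'(E)\|\leq p^{1/4}\quad\text{outside a set of measure }O(p^{-1/4}).
\end{equation}

\emph{The off-diagonal terms.} Write $\ell^2(Y;H)$ as an orthogonal sum of irreducible representations $W_\alpha$ of $Q$, each contained in an eigenspace of $A_Y$, with eigenvalue $\lambda_\alpha$. An entry of $g_q$ equals
$$
\sum_\alpha\frac{\langle U_q\xi_\alpha,\eta_\alpha\rangle}{\lambda_\alpha-E},
$$
where $\xi_\alpha,\eta_\alpha\in W_\alpha$ are the components of two unit vectors $\xi,\eta$, each supported at one vertex. By Schur orthogonality, the mean of $|\langle U_q\xi_\alpha,\eta_\alpha\rangle|^2$ over $q\in Q$ is $\|\xi_\alpha\|^2\|\eta_\alpha\|^2/\dim W_\alpha$. The projections of $\xi$ and $\eta$ to the $Q$-invariant vectors have norm $|Q|^{-1/2}$. By Cauchy--Schwarz,
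\begin{equation}\label{eq:schur}
\frac1{|Q|}\sum_{q\in Q}\sum_\alpha|\langle U_q\xi_\alpha,\eta_\alpha\rangle|\leq\sqrt{\frac2{p-1}}+\frac1{|Q|}.
\end{equation}

Choose $q_1,q_2,q_3\in Q$ independently and uniformly, and mark the edges $q_i\to q_ix$. The hypotheses of Lemma~\ref{lem:links} hold with probability $1-O(p/|Q|)$. Put $g_{ij}=g_{q_i^{-1}q_j}$. By \eqref{eq:schur} and Markov's inequality, we can fix the $q_i$ so that these hypotheses hold and every entry of every $g_{ij}$ with $i\neq j$ has total weight $O(p^{-1/2})$. For any fixed $c>0$, \eqref{eq:boole} now gives
\begin{equation}\label{eq:offdiag}
\sum_{i\neq j}\|g_{ij}(E)\|\leq c\,p^{-1/4}\quad\text{outside a set of measure }O(c^{-1}p^{-1/4}).
\end{equation}

\emph{Invertibility.} Let $P$ be given by Lemma~\ref{lem:links}, and let $e_1,e_2,e_3$ be any projections on a space $\V$. With $\iota_i=U_{q_i}\iota$ we have $V_i=\iota_iv\iota_i^*$. Recall that $1+BB'$ is invertible if and only if $1+B'B$ is. It follows that $E$ is outside the spectrum of \eqref{eq:linked} if the block matrix
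$$
\big(\delta_{ij}+v\,g_{ij}(E)\otimes e_ie_j\big)_{i,j=1}^3\quad\text{on}\quad\bigoplus_{i=1}^3\C^r\otimes e_i\V
$$
is invertible. Its diagonal blocks are $(1+vg_1)\otimes1$, and the resolvent identity gives $(1+vg_1)^{-1}=1-vg'$. So the matrix is invertible whenever
$$
\big(1+\|v\|\,\|g'\|\big)\,\|v\|\sum_{i\neq j}\|g_{ij}\|<1.
$$
This condition does not involve the $e_i$. By \eqref{eq:diag} and \eqref{eq:offdiag}, with $c$ small in terms of $A$, it holds outside a set of measure $O(p^{-1/4})$. Thus $|\sigma(A^P)|=O(p^{-1/4})$.
\end{proof}

\section{Gaps at prescribed energies}\label{sec:energy}

We now allow $H$ to be infinite-dimensional and prove the central result.

\begin{proposition}\label{prop:countable}
For every operator $A$ over $F$ there is a countable set $\mathcal C(A)\subset\R$ such that, for each $E\in\R\setminus\mathcal C(A)$, some labelled graph $P$ satisfies $E\notin\sigma(A^P)$.
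\end{proposition}

\subsection{Bloch waves}
The \emph{$x$-wire} is the $F$-set $\Z$ on which $x$ adds $1$ and $y$ acts trivially. The $y$-wire is defined by exchanging $x$ and $y$. Let $\deg_x(g)$ be the exponent sum of $x$ in $g$. On the $x$-wire, $A$ acts on $m\mapsto e^{i\theta m}\varphi$ through
$$
A_x(\theta)=\sum_ge^{i\theta\deg_x(g)}a_g .
$$
This is an entire family of compact operators, self-adjoint for real $\theta$. By Rellich's theorem \cite[Chapter VII]{Kato}, near any real $\theta$ its eigenvalues close to a given nonzero number form finitely many analytic branches, with analytic orthonormal eigenvectors. The same applies to $A_y(\theta)$.

Call $E\neq0$ \emph{regular} if no branch of either wire takes the value $E$ with zero derivative. All but countably many $E$ are regular.

At a regular $E$ there are finitely many \emph{channels} $j=1,\dots,N$, where $N=0$ is allowed. A channel consists of one of the two wires, a point $\theta_j\in\R/2\pi\Z$, and a branch taking the value $E$ at $\theta_j$. Let $v_j\neq0$ be the derivative of this branch and $\varphi_j$ its unit eigenvector there. Put
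$$
k_j=\operatorname{sgn}(v_j)\,\theta_j .
$$
Near a regular energy, $k_j$ is an analytic function of $E$, and $k_j'(E)=1/|v_j|>0$.

\begin{lemma}\label{lem:bloch}
Let $E$ be regular. There are $C,\kappa>0$, independent of $\ell$ and $\V$, with the following property. Suppose that $u\colon\{0,\dots,\ell\}\to H\otimes\V$ has $\sup\|u\|\leq1$ and satisfies $(A-E)u=0$ on one of the wires for $R<m<\ell-R$. Then there are $\alpha_j\in\V$ with $\|\alpha_j\|\leq C$ such that
\begin{equation}\label{eq:bloch}
\Big\|u(m)-\sum_je^{i\theta_jm}\varphi_j\otimes\alpha_j\Big\|\leq C\big(e^{-\kappa m}+e^{-\kappa(\ell-m)}\big),
\end{equation}
where the sum is over the channels of that wire.
\end{lemma}

\begin{proof}
Take the $x$-wire. By the analytic Fredholm theorem, $(A_x(\theta)-E)^{-1}$ is meromorphic. Choose $\kappa>0$ such that its only poles with $|\operatorname{Im}\theta|\leq\kappa$ are the $\theta_j$. These poles are simple, and channel $j$ contributes $\varphi_j\varphi_j^*/v_j$ to the residue. Define
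$$
K(m)=\frac1{2\pi}\int_{i\kappa}^{2\pi+i\kappa}e^{im\theta}(A_x(\theta)-E)^{-1}\,d\theta .
$$
For $m\geq0$ we have $K(m)=O(e^{-\kappa m})$. For $m<0$, moving the contour to $\operatorname{Im}\theta=-\kappa$ gives
$$
K(m)=-i\sum_jv_j^{-1}e^{i\theta_jm}\varphi_j\varphi_j^*+O(e^{-\kappa|m|}).
$$
Extend $u$ by zero and put $w=(A-E)u$. Then $u=K*w$, and $w$ is bounded and supported within distance $R$ of $\{0,\ell\}$. The part of $w$ near $0$ contributes $O(e^{-\kappa m})$ to $u(m)$. The part near $\ell$ contributes a sum of the required form, up to $O(e^{-\kappa(\ell-m)})$.
\end{proof}

\subsection{Scattering at a crossing}
Let $Y_\infty$ be the Schreier graph obtained by identifying the vertices $0$ of the two wires and deleting the two loops there. It has a central vertex $o$ and two axes, and away from $o$ each axis is a wire.

Fix a regular $E$. A \emph{scattering solution} is a function $u\colon Y_\infty\to H$ with $(A-E)u=0$ which, as $m\to\pm\infty$ along each axis, equals
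$$
\sum_j\alpha_j^\pm e^{i\theta_jm}\varphi_j
$$
up to an exponentially small error. Define $\alpha^{\rm in},\alpha^{\rm out}\in\C^N$ by
$$
(\alpha_j^{\rm in},\alpha_j^{\rm out})=|v_j|^{1/2}
\begin{cases}(\alpha_j^-,\alpha_j^+)&\text{if }v_j>0,\\(\alpha_j^+,\alpha_j^-)&\text{if }v_j<0.\end{cases}
$$

\begin{lemma}\label{lem:scattering}
There is a unitary $N\times N$ matrix $S$ such that $\alpha^{\rm out}=S\alpha^{\rm in}$ for every scattering solution.
\end{lemma}

\begin{proof}
Let $\chi_n$ be the indicator function of the ball of radius $n$ about $o$. Since $(A-E)u=0$ and $\chi_nu$ is finitely supported, $\langle i[A,\chi_n]u,u\rangle=0$. For large $n$ this expression is a sum of four terms, one for each end of $Y_\infty$.

Average it over $1\leq n\leq n_0$ and let $n_0\to\infty$. Products of waves with different values of $\theta$ average to zero. Two channels $j,j'$ of the $x$-wire with the same $\theta$ contribute through $\langle A_x'(\theta_j)\varphi_j,\varphi_{j'}\rangle$, with opposite signs at the two ends. Differentiating the eigenvalue equation shows that this number is $v_j\delta_{jj'}$. The $y$-wire is treated in the same way, and we obtain
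$$
\sum_jv_j\big(|\alpha_j^+|^2-|\alpha_j^-|^2\big)=0,\qquad\text{that is,}\qquad\|\alpha^{\rm out}\|=\|\alpha^{\rm in}\|.
$$
Scattering solutions form a vector space. So $\alpha^{\rm in}\mapsto\alpha^{\rm out}$ is a well-defined isometry on a subspace of $\C^N$, and it extends to a unitary matrix.
\end{proof}

\subsection{Length as a spectral parameter}
We define $\mathcal C(A)$ to consist of:
\begin{enumerate}
\item the energies that are not regular, including $0$;
\item the eigenvalues of $A_{Y_\infty}$ on $\ell^2(Y_\infty;H)$;
\item the regular energies $E$ for which some $n\in\Z^N$ satisfies $\sum_jn_jk_j(E)\in2\pi\Z$ and $\sum_jn_jk_j'(E)\neq0$.
\end{enumerate}
The second set is countable because $\ell^2(Y_\infty;H)$ is separable. For fixed $n$, the solutions of the condition in (3) are isolated among the regular energies. So $\mathcal C(A)$ is countable.

\begin{lemma}\label{lem:kronecker}
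Let $E\notin\mathcal C(A)$. There are positive integers $d_1,\dots,d_N$ such that, for every $s\in\R$, some sequence of integers $\ell_n\to\infty$ satisfies $e^{i\ell_nk_j}\to e^{isd_j}$ for all $j$.
\end{lemma}

\begin{proof}
Let $L=\{n\in\Z^N:\sum_jn_jk_j\in2\pi\Z\}$. By Kronecker's theorem, the limit points of $\ell(k_1,\dots,k_N)$ in $(\R/2\pi\Z)^N$ as $\ell\to\infty$ form the annihilator of $L$. Since $E$ is not of type (3), the rational subspace $L^\perp\subset\R^N$ contains the vector $(k_j'(E))_j$, whose entries are positive. Hence it contains a vector $d$ with positive integer entries, and $sd$ annihilates $L$ for every $s$.
\end{proof}

Let $P_\ell$ be the labelled graph obtained by closing up each axis of $Y_\infty$ into a cycle of length $\ell$ through $o$. We label the middle edge of the long $x$-cycle by $x$, the middle edge of the long $y$-cycle by $y$, and all other edges by $1$. For a channel $j$ of the $x$-wire put $\gamma_j=x^{-\operatorname{sgn}v_j}$, and for a channel of the $y$-wire put $\gamma_j=y^{-\operatorname{sgn}v_j}$.

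\begin{lemma}\label{lem:long}
Let $E\notin\mathcal C(A)$. Suppose that $\ell_n\to\infty$, that $e^{i\ell_nk_j}\to z_j$ for all $j$, and that $E$ is an eigenvalue of $(P_{\ell_n}\rho_n)(A)$ for representations $\rho_n$. Then there is a nonzero $\beta\in\C^N\otimes\V_\omega$ with
\begin{equation}\label{eq:secular}
\beta=(S\otimes1)\,\mathrm{diag}\big(z_j\,\rho_\omega(\gamma_j)\big)\,\beta .
\end{equation}
\end{lemma}

\begin{proof}
Choose eigenvectors $u_n$, viewed as functions on the vertices with values in $H\otimes\V_n$, such that $\sup\|u_n\|=1$. On the long $x$-cycle, multiply the values beyond the labelled edge by $\rho_n(x)$. The resulting function on $\{0,\dots,\ell_n\}$ satisfies the hypothesis of Lemma~\ref{lem:bloch}. We treat the $y$-cycle likewise and obtain bounded amplitudes $\alpha_{j,n}\in\V_n$.

Any fixed ball about $o$ in $Y_\infty$ is also a ball in $P_{\ell_n}$ for large $n$. We have $u_n=E^{-1}(P_{\ell_n}\rho_n)(A)u_n$, so by Lemma~\ref{lem:limit} the pointwise ultralimit is a function $u\colon Y_\infty\to H\otimes\V_\omega$. It satisfies $(A-E)u=0$. By \eqref{eq:bloch}, it has the asymptotics of a scattering solution, with amplitudes in $\V_\omega$. On the $x$-axis these are
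$$
\alpha_j^+=\lim_\omega\alpha_{j,n},\qquad\alpha_j^-=\lim_\omega e^{i\theta_j\ell_n}\rho_n(x)^{-1}\alpha_{j,n},
$$
and similarly on the $y$-axis. For either sign of $v_j$, this says that
$$
\alpha_j^{\rm in}=z_j\,\rho_\omega(\gamma_j)\,\alpha_j^{\rm out}.
$$
Applying Lemma~\ref{lem:scattering} to the components of $u$ in an orthonormal basis of $\V_\omega$ gives $\alpha^{\rm out}=(S\otimes1)\alpha^{\rm in}$. So $\beta=\alpha^{\rm out}$ satisfies \eqref{eq:secular}.

Suppose that $\beta=0$. Then $u$ decays exponentially, and so $u=0$, because $E$ is not an eigenvalue of $A_{Y_\infty}$. Thus $u_n\to0$ along $\omega$ on every ball about $o$. By \eqref{eq:bloch}, outside the ball of radius $m_0$ we have $\|u_n\|\leq\sum_j\|\alpha_{j,n}\|+2Ce^{-\kappa m_0}$, and $\|\alpha_{j,n}\|\to0$ along $\omega$. For large $m_0$ this contradicts $\sup\|u_n\|=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:countable}]
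Fix $E\notin\mathcal C(A)$. If $N=0$, then \eqref{eq:secular} has no nonzero solution, so Lemmas~\ref{lem:limit} and~\ref{lem:long} show that $E\notin\sigma(A^{P_\ell})$ for large $\ell$. Assume $N\geq1$, and let $d_j$ be given by Lemma~\ref{lem:kronecker}.

For a representation $\rho$ on $\V$, define a unitary operator $T_\rho$ on vectors $\psi=(\psi_{j,m})$, where $\psi_{j,m}\in\V$ and $0\leq m<d_j$, by
$$
(T_\rho\psi)_{j,m}=\psi_{j,m-1}\quad(m\geq1),\qquad(T_\rho\psi)_{j,0}=\sum_{j'}S_{jj'}\,\rho(\gamma_{j'})\,\psi_{j',d_{j'}-1}.
$$
Then $T_\rho+T_\rho^*=\rho(B)$ for an operator $B$ over $F$ with finite-dimensional coefficient space. By Proposition~\ref{prop:measure}, there is a labelled graph $P'$ with $|\sigma(B^{P'})|<4$. We can therefore choose $s\in\R$ with
\begin{equation}\label{eq:choice}
2\cos s\notin\sigma(B^{P'}).
\end{equation}
Finally, choose $\ell_n\to\infty$ with $e^{i\ell_nk_j}\to e^{isd_j}$.

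We claim that $P=P_{\ell_n}P'$ works for some $n$. Otherwise, by Lemma~\ref{lem:limit}, $E$ is an eigenvalue of $(P_{\ell_n}(P'\rho_n))(A)$ for some $\rho_n$ and every $n$. The ultraproduct of the $P'\rho_n$ is $\rho:=P'\rho_\omega$. Lemma~\ref{lem:long} gives $\beta\neq0$ with
$$
\beta_j=\sum_{j'}S_{jj'}\,e^{isd_{j'}}\rho(\gamma_{j'})\,\beta_{j'} .
$$
Put $\psi_{j,m}=e^{ism}\beta_j$. Then $T_\rho\psi=e^{-is}\psi$, so $2\cos s$ is an eigenvalue of $\rho(B)=\rho_\omega(B^{P'})$. This contradicts \eqref{eq:choice}.
\end{proof}

\section{Spectra of dimension zero}\label{sec:thin}

\begin{proposition}\label{prop:content}
Let $A$ be an operator over $F$, and let $\nu,\varepsilon\in(0,1)$. There is a labelled graph $P$, with more than one vertex, such that $\sigma(A^P)$ is covered by finitely many intervals $I$ with $\sum|I|^\nu<\varepsilon$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:countable}, the compact set $\{0\}\cup\bigcap_P\sigma(A^P)$ is countable. Cover it by finitely many open intervals with $\sum|I|^\nu<\varepsilon/2$, and let $\mathcal K$ be the part of $\sigma(A)$ that is left uncovered. Since $\mathcal K$ is compact, there are labelled graphs $P_1,\dots,P_r$ and $\delta>0$ such that every $E\in\mathcal K$ satisfies $|E|\geq\delta$ and
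\begin{equation}\label{eq:insulate}
\dist\big(E,\sigma(A^{P_i})\big)\geq\delta\quad\text{for some }i.
\end{equation}
Below, $\ell$ is a large integer, and the positive constants $b,C,\kappa$ do not depend on $\ell$ or $E$.

\emph{The graph.} Let $\Omega_\ell=\{1,\dots,\ell\}$, with $x$ acting as $(1\,2)(3\,4)\cdots$ and $y$ as $(2\,3)(4\,5)\cdots$. Put $Z_i=P_i\Omega_\ell$. This is a connected graph with $O(\ell)$ vertices. Call the $\Omega_\ell$-coordinate of a vertex its \emph{height}. Choose $b$ so that the height changes by at most $b$ along any path of length at most $R$.

Two disjoint finite connected Schreier graphs can be \emph{joined} by choosing an $x$-edge in each and exchanging their terminal vertices. The result is connected. Form an \emph{arm} by joining $Z_1,\dots,Z_r$ in a row, each time using an edge that starts at height $\ell$ in $Z_i$ and an edge that starts at height $1$ in $Z_{i+1}$.

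Now take a graph with three vertices, on which $x$ acts trivially and $y$ acts cyclically. Join each of its three $x$-loops to a separate copy of the arm, at height $1$ in $Z_1$. Call the result $Y$. In each arm, mark an $x$-edge that starts at height $\ell$ in $Z_r$. No $x$-cycle meets two arms, so Lemma~\ref{lem:links} applies for large $\ell$. Let $P$ be the labelled graph that it provides.

\emph{Decay along the arms.} Let $E\in\mathcal K\cap\sigma(A^P)$. Then $E$ is an eigenvalue of an operator $\widehat A$ of the form \eqref{eq:linked}. Let $u$ be a unit eigenvector, and choose $i$ as in \eqref{eq:insulate}.

Consider the copy of $Z_i$ in one arm. At heights between $3b$ and $\ell-3b$, the operator $\widehat A$ agrees with $A_{Z_i}\otimes1$. Let $\chi$ be the indicator function of the heights between $5b$ and $\ell-5b$. Then $w=(A_{Z_i}\otimes1-E)\chi u$ has norm at most $C$ and is supported at heights within $6b$ of $0$ or $\ell$.

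We use the Combes--Thomas argument. Let $\phi$ be the minimum of the height and $\ell$ minus the height. For small $\kappa$, conjugation by $e^{\kappa\phi}$ changes $A_{Z_i}$ by at most $\delta/2$ in norm. By \eqref{eq:pullback} and \eqref{eq:insulate},
$$
\|e^{\kappa\phi}\chi u\|\leq\frac2\delta\|e^{\kappa\phi}w\|\leq C.
$$
So the restriction of $u$ to the heights within $2b$ of $\ell/2$ has norm at most $Ce^{-\kappa\ell/2}$.

\emph{Locating $E$.} Cut each arm at height $\ell/2$ in its copy of $Z_i$. This divides $Y$ into a central part and three outer parts, and gives $u=u_0+u_1+u_2+u_3$ with
$$
\|(\widehat A-E)u_j\|\leq Ce^{-\kappa\ell/2}\qquad(0\leq j\leq3).
$$
One of the $u_j$ has norm at least $1/2$. On $u_0$, the operator $\widehat A$ acts as $A_Y\otimes1$. On $u_j$ with $j\geq1$, it acts as
$$
A_Y\otimes(1-e_j)+(A_Y+V_j)\otimes e_j.
$$
Hence $E$ lies within $Ce^{-\kappa\ell/2}$ of the spectrum of one of the four operators $A_Y$, $A_Y+V_1$, $A_Y+V_2$, $A_Y+V_3$.

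Each of these has $O(\ell)$ eigenvalues of absolute value at least $\delta/2$. Indeed, approximating the $a_g$ by operators of finite rank shows that it lies within $\delta/4$ of an operator of rank $O(|Y|)$. So $\mathcal K\cap\sigma(A^P)$ is covered by $O(\ell)$ intervals of length $O(e^{-\kappa\ell/2})$. They contribute $O(\ell e^{-\nu\kappa\ell/2})$ to $\sum|I|^\nu$, which is less than $\varepsilon/2$ for large $\ell$. By \eqref{eq:monotone}, the rest of $\sigma(A^P)$ is covered by the intervals chosen at the start.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $A$ and $f$ be as in Section~\ref{ssec:manifolds}, and put $f_J=f/(J+1)$.

(1) The set $\mathcal C'=\mathcal C(A)\cup\bigcup_P\mathcal C(A^P)$ is countable. Since $f$ is analytic and nonconstant, so is
$$
\mathcal C=\{(\lambda,J):f_J(\lambda)\in\mathcal C'\}.
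$$
Let $\Pi$ be finite and disjoint from $\mathcal C$, and let $E_1,\dots,E_r$ be the values $f_J(\lambda)$ with $(\lambda,J)\in\Pi$. Proposition~\ref{prop:countable} gives $P_1$ with $E_1\notin\sigma(A^{P_1})$. Applied to $A^{P_1}$, it gives $P_2$ with $E_2\notin\sigma(A^{P_1P_2})$, and so on. By \eqref{eq:monotone}, the closed set $\sigma(A^P)$ with $P=P_1\cdots P_r$ contains none of the $E_i$. By \eqref{eq:transfer} and continuity of $f$, there is $\delta>0$ such that the required inequality holds on every cover $X_{P\Omega}$.

It remains to choose $\Omega$. Embed $F$ as a subgroup of finite index in $\mathrm{SL}_2(\Z)$, and let $\Omega_n$ be its image modulo $3^n$. By Selberg's theorem, these Cayley graphs form an expander family. The manifolds $X_n=X_{P\Omega_n}$ are regular covers of one closed manifold, with deck groups $\Omega_n$. By the theorem of Brooks \cite{Brooks}, expansion of the Cayley graphs implies $\inf_n\lambda_1(X_n)>0$.

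(2) Apply Proposition~\ref{prop:content} repeatedly to choose $P_1,P_2,\dots$ such that, for $P^{(k)}=P_1\cdots P_k$, the set $\sigma(A^{P^{(k)}})$ is covered by intervals with
$$
\sum|I|^{1/(k+1)}<\frac1{k+1}.
$$
Then $\mathcal S=\bigcap_k\sigma(A^{P^{(k)}})$ is closed and has Hausdorff dimension zero. The same is true of $\mathcal S_J=f_J^{-1}(\mathcal S)\cap[0,\infty)$, because $f_J$ is a local diffeomorphism outside a discrete set.

Let $F_k\subset F$ be the stabilizer of the base vertex of $P^{(k)}$, and let $\eta_k\colon F_k\to F$ be the holonomy. The groups $F_k$ strictly decrease, and the kernels of the $\eta_k$ increase. So $F_\infty=\bigcap_kF_k$ has infinite index and contains every $\ker\eta_k$. For $n\leq\infty$, let $X_n$ be the cover associated with $F_n\backslash F$.

If $k\leq n\leq\infty$, then $F_n\backslash F=P^{(k)}\Omega$ with $\Omega=\eta_k(F_n)\backslash F$. So \eqref{eq:transfer} shows that $f_J$ maps $\spec(\Delta_J|X_n)$ into $\sigma(A^{P^{(k)}})$. The same holds for $n<k$, since eigensections on $X_n$ lift to $X_k$. Hence $\spec(\Delta_J|X_n)\subset\mathcal S_J$ for all $n\leq\infty$.
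\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:gaps} and~\ref{thm:thin}]
The group $\pi_1M$ is large \cite{Agol}. Apply Theorem~\ref{thm:general} to the Laplacians on the bundles $(T^*M)^{\otimes J}$ and use \eqref{eq:dictionary}. On each component of $U$, the map $t\mapsto t^2+J+1$ is continuous, at most two-to-one, and locally bi-Lipschitz away from $t=0$. So preimages of countable sets are countable, and preimages of closed sets of dimension zero are closed of dimension zero.
\end{proof}

\section{Final remarks}\label{sec:final}

Bootstrap and trace formula bounds force the spectrum into explicit windows. Theorem~\ref{thm:gaps} limits what such bounds can say at large volume: the set of points that are approached by the spectrum of every tower over $M$ is countable. Theorem~\ref{thm:thin} shows that the limiting spectrum of a tower can be singular with respect to the Plancherel measure, in contrast with the situation in higher rank.

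Our argument does not identify the exceptional set $\mathcal C$, and so it does not decide the question for any one point named in advance. Some exceptions are necessary, because $\sigma(M)\subset\sigma(M_n)$ for every cover. The covers we construct also have positive first Betti number, so $(0,1)$ always lies in their spectrum, and our results do not contain those of \cite{AAGLZ}. For such points one can still ask for isolation.

\begin{problem}
Given $M$ and an arbitrary point of $U$, is there a tower over $M$ whose spectra avoid a punctured neighborhood of that point?
\end{problem}

In the tower of Theorem~\ref{thm:thin}, the links become sparser at each stage, and we obtain no lower bound on $\lambda_1$.

\begin{problem}
Is there a tower with $\inf_n\lambda_1(M_n)>0$ for which the closure of $\bigcup_n\sigma(M_n)$ has measure zero?
\end{problem}

\end{document}
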